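# The Boltzmann equation with specular reflection in arbitrary bounded domains with large potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the cutoff Boltzmann equation in a bounded domain $\Omega\subset\mathbb R^3$ with specular reflection and an external potential of arbitrary size. For every Lipschitz domain we prove global existence, uniqueness and exponential convergence to equilibrium near the Maxwellian, in weighted $L^p$ spaces. No convexity or symmetry is assumed. The main tool is a pair of Strichartz estimates for billiard flows, derived from compensated integrability. For smooth domains without contacts of infinite order we also prove exponential decay in weighted $L^\infty$. This covers all real-analytic domains, with or without gravity.

## 1. Introduction

### 1.1. The problem

Let $\Omega\subset\mathbb R^3$ be a bounded connected Lipschitz domain with outer normal $n$. Put $D=\Omega\times\mathbb R^3$ and let $\Phi\in C^2(\mathbb R^3)$. We study
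$$
\begin{aligned}
&\partial_tF+v\cdot\nabla_xF-\nabla\Phi\cdot\nabla_vF=Q(F,F)&&\text{in }D,\\
&F(t,x,v)=F(t,x,v-2(v\cdot n)n)&&\text{for }x\in\partial\Omega,
\end{aligned}\tag{1}
$$
where
$$Q(F,F)(v)=\iint_{\mathbb R^3\times\mathbb S^2}B\,[F(u')F(v')-F(u)F(v)]\,d\omega\,du,$$
$v'=v+((u-v)\cdot\omega)\omega$ and $u'=u+v-v'$. The kernel is
$$B=|v-u|^\gamma\, b\Big(\omega\cdot\frac{v-u}{|v-u|}\Big),\qquad 0\le\gamma\le1,$$
with $b$ even and $0<b(s)\le C|s|$ almost everywhere. Hard spheres are included.

Let $H=|v|^2/2+\Phi(x)$. The question is whether data near the Maxwellian $e^{-H}$ generate unique global solutions that converge to equilibrium.

### 1.2. Previous results

Kim [15] proved this for large $C^3$ potentials in a periodic box, where there is no wall. Wang and Wang [24] extended his result to a class of large-amplitude data.

With a specular wall, the problem goes back to an announcement of Shizuta and Asano [23] in 1977. It has been solved, in weighted $L^\infty$, in the following geometries:

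- analytic strictly convex domains, with $\Phi=0$ (Guo [12]);
- $C^3$ strictly convex domains, with a small potential (Kim and Lee [16]; see Duan, Ko and Lee [9] for large-amplitude data when $\Phi=0$);
- periodic cylinders with analytic non-convex cross-section, with $\Phi=0$ (Kim and Lee [17]);
- solid tori obtained by rotating a strictly convex analytic curve, with $\Phi=0$ (Ko, Kim and Lee [18]).

To our knowledge, general three-dimensional domains have remained open, even for analytic boundaries and $\Phi=0$. The obstruction is described in [18]. The $L^2$–$L^\infty$ method needs the map from initial velocity to later position to be nondegenerate, uniformly in the starting point. In a non-convex domain, rays graze the wall and can reflect infinitely often in finite time.

In general smooth domains, one has renormalized solutions without uniqueness [20] and linear $L^2$ decay [2]. There is also a theory for the non-cutoff equation [7], whose regularizing effect is absent here.

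### 1.3. Results

Put $f_*=e^{-H/2}$ and write $F=f_*f$. Thus $f=f_*$ corresponds to the Maxwellian. Define
$$G(f,g)=\iint Bf_*(x,u)f(u')g(v')\,d\omega\,du,\qquad \ell[f]=\iint Bf_*(x,u)f(u)\,d\omega\,du .$$

Let $Z_t=(X_t,V_t)$ be the billiard flow in $D$ with force $-\nabla\Phi$. It is defined almost everywhere (Section 2). We write $\mathcal Tf=S$ if, for almost every $z\in D$, the function $t\mapsto f(t,Z_tz)$ is absolutely continuous with derivative $S(t,Z_tz)$. A *solution* is a nonnegative function satisfying
$$\mathcal Tf+\ell[f]f=G(f,f).\tag{2}$$
This is the usual mild form of (1). Continuity across reflections is the boundary condition.

Let $\langle v\rangle=(1+|v|^2)^{1/2}$, and let $L^p_\beta$ have norm $\|f\|_{p,\beta}=\|\langle v\rangle^\beta f\|_{L^p(D)}$.

Let $\mathcal N$ be the span of $1$, $H$ and the functions $r(x)\cdot v$, where $r(x)=r_0+r_1\times x$ satisfies $r\cdot n=0$ on $\partial\Omega$ and $r\cdot\nabla\Phi=0$ in $\Omega$. Each $\psi\in\mathcal N$ is a collision invariant and is constant along billiard trajectories. Hence $e^\psi f_*$ is a stationary solution for small $\psi\in\mathcal N$.

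**Theorem 1.** *Let $\Omega$ be any bounded connected Lipschitz domain and $\Phi$ any $C^2$ potential. Let $80\le p<\infty$ and $\beta\ge9$.*

*(a) For every $R>0$ there is $T>0$ such that each $f_0\ge0$ with $\|f_0\|_{p,\beta}\le R$ generates a solution $f\in C([0,T];L^p_\beta)$. It is the only solution bounded in $L^p_\beta$. Two such solutions satisfy*
$$\sup_{[0,T]}\|f-\tilde f\|_{p/2,\beta-2}\le C\|f_0-\tilde f_0\|_{p/2,\beta-2}.$$

*(b) There are $\varepsilon_0,\lambda,C>0$ such that, if $\|f_0-f_*\|_{p,\beta}\le\varepsilon_0$, the solution is global and*
$$\|f(t)-f_\infty\|_{p,\beta}\le Ce^{-\lambda t}\|f_0-f_*\|_{p,\beta}.$$
*Here $f_\infty=e^\psi f_*$, where $\psi$ is the unique small element of $\mathcal N$ such that $\int_D(f_0-f_\infty)f_*\varphi=0$ for all $\varphi\in\mathcal N$.*

Since $L^\infty_{\beta+1}\subset L^p_\beta$, the theorem applies to small bounded perturbations. It also allows unbounded data and regions of vacuum.

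For pointwise decay we assume the following finite-type condition.

**(FT)** *The boundary $\partial\Omega$ and the potential $\Phi$ are $C^\infty$, and no nonconstant solution of $\ddot x=-\nabla\Phi(x)$ has contact of infinite order with $\partial\Omega$.*

**Theorem 2.** *Assume (FT) and let $\beta\ge10$. There is $\lambda>0$ such that for every $A>0$ there are $\varepsilon_A,C_A>0$ with the following property. If*
$$f_0\ge0,\qquad\|f_0-f_*\|_{\infty,\beta}\le A,\qquad\|f_0-f_*\|_{L^2}\le\varepsilon_A,$$
*then the solution is global and*
$$\|f(t)-f_\infty\|_{\infty,\beta}\le C_Ae^{-\lambda t}\|f_0-f_*\|_{\infty,\beta}.$$

Condition (FT) holds for **every bounded real-analytic domain** when $\Phi$ is affine, that is, with no force or with constant gravity of any strength. Indeed, a line or parabola with contact of infinite order would lie entirely in the compact surface $\partial\Omega$.

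We do not claim $L^\infty$ bounds for all Lipschitz domains. The constants come from compactness arguments, and the thresholds for $p$ and $\beta$ are not optimized.

### 1.4. The method

The transport estimates behind Theorem 1 do not differentiate the billiard flow. They use only that it preserves volume and energy and that its velocities have bounded variation. Serre's compensated integrability [21] then gives two gains of integrability:

- velocity averages of transported $L^p$ data lie in $L^{4p/3}_{t,x}$;
- integration along trajectories maps $L^q_{t,x}$ to $L^{3q/2}_{x,v}$.

The quadratic gain term halves the exponent. Since $\frac43\cdot\frac12\cdot\frac32=1$, the estimate closes in $L^p$. The loss term is handled by its sign.

In the whole space, kinetic Strichartz estimates are due to Castella and Perthame [3]. They have been applied to the Boltzmann equation near vacuum, for example in [1, 5, 13].

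## 2. Strichartz estimates for billiards

### 2.1. The flow

The usual construction of the billiard flow [6, Ch. 6] works in Lipschitz domains, as follows. Modify $\Phi$ away from $\overline\Omega$ so that the free Hamiltonian flow $\phi_s$ is complete. The map $(s,\zeta)\mapsto\phi_s(\zeta)$ on $\mathbb R\times(\partial\Omega\times\mathbb R^3)$ is locally Lipschitz, with Jacobian $|v\cdot n|$.

By the area formula, almost every free orbit meets $\partial\Omega$ only transversally, at points where a tangent plane exists. Moreover, the first-exit map preserves the flux measure $|v\cdot n|\,dS\,dv$. Almost every entering orbit exits, since $D\cap\{H<h\}$ has finite volume.

Reflection preserves $H$ and the flux measure. So the billiard map is an invertible measure-preserving transformation of the finite measure space of incoming states with $H<h$. By Poincaré recurrence, the sum of the flight times diverges almost everywhere, in both time directions.

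The suspension of this map, together with the free flow on orbits that never meet the wall, defines $Z_t$. It preserves Lebesgue measure and $H$. Almost every trajectory has finitely many reflections in bounded time, all transversal.

Conservation of $H$ gives $\langle V_t\rangle\asymp\langle v\rangle$ uniformly in $t$; we use this without comment. The operators $U_tg=g\circ Z_{-t}$ form a bounded, strongly continuous group on $L^p_\beta$ for $p<\infty$.

**Lemma 3.** *The total variation of $t\mapsto V_t(x,v)$ on $[0,1]$ is at most $C\langle v\rangle^2$.*

*Proof.* A partition of unity gives a smooth vector field $N$ with $N\cdot n\ge c>0$ almost everywhere on $\partial\Omega$. The function $N(X_t)\cdot V_t$ is $O(\langle v\rangle)$, and its derivative between reflections is $O(\langle v\rangle^2)$. At a reflection it decreases by $|\Delta V|\,N\cdot n\ge c|\Delta V|$. Hence $\sum|\Delta V|\le C\langle v\rangle^2$. Between reflections, $\dot V$ is bounded. ∎

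### 2.2. The estimates

We use Serre's compensated integrability theorem ([21]; see [22, Theorem 3.1]). Let $\mathbf A$ be a compactly supported integrable field of positive semidefinite symmetric $4\times4$ matrices on $\mathbb R^4$, whose row divergence is a finite measure. Then
$$\int_{\mathbb R^4}(\det\mathbf A)^{1/3}\le C\|\operatorname{Div}\mathbf A\|_{\mathcal M}^{4/3}.\tag{3}$$

Let $dm=\langle v\rangle^2dx\,dv$ and $\Omega_T=(0,T)\times\Omega$.

**Lemma 4.** *For measurable $E\subset D$, the density $\rho_E(t,x)=\int U_t\mathbf 1_E\,dv$ satisfies*
$$\|\rho_E\|_{L^2(\Omega_1)}\le C\,m(E)^{2/3}.$$

*Proof.* By monotone convergence we may assume that $E$ is bounded. Set
$$\mathbf A(t,x)=\int(1,v)\otimes(1,v)\,U_t\mathbf 1_E\,dv$$
on $\Omega_1$, and $\mathbf A=0$ elsewhere. For $\varphi\in C_c^1(\mathbb R^4;\mathbb R^4)$, preservation of measure gives
$$\int\mathbf A:\nabla_{t,x}\varphi=\int_E\int_0^1(1,V_t)\cdot\frac d{dt}\varphi(t,X_t)\,dt\,dz.$$
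Integrate by parts in $t$ and use Lemma 3. The right side is at most $C\|\varphi\|_\infty m(E)$ in absolute value. Therefore $\|\operatorname{Div}\mathbf A\|_{\mathcal M}\le Cm(E)$.

Fix $(t,x)$ with $\rho_E>0$. Let $W=\{v:U_t\mathbf 1_E(x,v)=1\}$, and let $\bar v$ be its barycenter. Then
$$\det\mathbf A=\rho_E\det\Pi,\qquad \Pi=\int_W(v-\bar v)\otimes(v-\bar v)\,dv.$$
A volume-preserving linear change of $v$ makes $\Pi$ scalar without changing its determinant. Among sets of volume $\rho_E$, the ball minimizes $\operatorname{tr}\Pi$. Hence $\det\Pi\ge c(\rho_E^{5/3})^3$, and so $(\det\mathbf A)^{1/3}\ge c\rho_E^2$. Now apply (3). ∎

For a function $h(x,v)$, write
$$[h]_{s,\alpha}(x)=\|\langle v\rangle^\alpha h(x,\cdot)\|_{L^s(\mathbb R^3)}.$$

**Proposition 5.** *For $40\le p<\infty$ and $T\le1$,*
$$\Big\|\int\langle v\rangle^{-4}U_tg\,dv\Big\|_{L^{8/3}(\Omega_1)}\le C\|g\|_{L^2(m)},\tag{4}$$
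$$\big\|[U_th]_{p/2,-1/4}\big\|_{L^{4p/3}(\Omega_1)}\le C\|h\|_{L^p(D)},\tag{5}$$
$$\Big\|\langle v\rangle^{-1/4}\int_0^T|a(t,X_t)|\,dt\Big\|_{L^p(D)}\le CT^{1/2}\|a\|_{L^{2p/3}(\Omega_T)}.\tag{6}$$

*Proof.* By Lemma 4, the operator in (4) has restricted type $(3/2,2)$ with respect to $m$. It is also bounded on $L^\infty$. The off-diagonal Marcinkiewicz theorem [11, Theorem 1.4.19] gives strong type $(2,8/3)$, which is (4).

Apply (4) to $g=\langle v\rangle^{-1}|h|^{p/2}$. Since $p/8\ge5$, this gives (5).

For (6), let $a\ge0$ and $\mathcal Xa=\langle v\rangle^{-2}\int_0^1a(t,X_t)\,dt$. If $E$ is a bounded subset of $\{\mathcal Xa>\Lambda\}$, then
$$\Lambda\,m(E)\le\int_{\Omega_1}a\rho_E\le C\|a\|_{L^2}\,m(E)^{2/3}.$$
Thus $\mathcal X$ maps $L^2$ to $L^{3,\infty}(m)$. It is bounded on $L^\infty$, so by interpolation it maps $L^4$ to $L^6(m)$:
$$\int_D\langle v\rangle^{-10}\Big(\int_0^1a(t,X_t)\,dt\Big)^6dz\le C\|a\|_{L^4}^6.$$
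Apply this to $a^{p/6}\mathbf 1_{t<T}$ and use
$$\Big(\int_0^Ta\,dt\Big)^p\le T^{p-6}\Big(\int_0^Ta^{p/6}dt\Big)^6.$$
Since $10/p\le1/4$ and $1-6/p\ge1/2$, we obtain (6). ∎

## 3. Collision estimates

**Lemma 6.** *Let $\alpha>6$ and $4\le s\le\infty$. Then*
$$|G(f,g)|\le C\langle v\rangle^{-\alpha-1/2}[f]_{s,\alpha}[g]_{s,\alpha},\qquad|\ell[f]|\le C\langle v\rangle[f]_{s,\alpha}.\tag{7}$$
*Consequently,*
$$\|G(f,g)\|_{L^2(D)}+\|\ell[f]g\|_{L^2(D)}\le C\|f\|_{s,\alpha}\|g\|_{s,\alpha}.\tag{8}$$

*Proof.* The bound on $\ell$ is Hölder's inequality, and (8) follows from (7) by Hölder's inequality. It remains to estimate $G$.

Use Carleman's variables
$$v'=v+y,\qquad u'=v+z,\qquad u=v+y+z,\qquad y\perp z.$$
Writing $y=\varrho\,\omega$ with $\varrho\in\mathbb R$, we have $du=d\varrho\,dS_{\omega^\perp}(z)$ and $B\le C|\varrho|\,|y+z|^{\gamma-1}$. Therefore
$$B\,d\omega\,du\le C|y+z|^{\gamma-1}\delta(y\cdot z)\,dy\,dz,$$
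where
$$\delta(y\cdot z)\,dy\,dz=|y|^{-1}dS_{y^\perp}(z)\,dy=|z|^{-1}dS_{z^\perp}(y)\,dz.$$

Since $|v|^2\le|u'|^2+|v'|^2$,
$$\frac{\langle v\rangle^\alpha}{\langle u'\rangle^\alpha\langle v'\rangle^\alpha}\le C\big(\langle u'\rangle^{-\alpha}+\langle v'\rangle^{-\alpha}\big).$$
By symmetry in $(y,z)$ it suffices to treat the first term. Put $k=\alpha/2>3$. As $y=u-u'$,
$$f_*(x,u)\langle u'\rangle^{-\alpha}\le C\langle y\rangle^{-k}\langle v+z\rangle^{-k}.$$
With $h_1=\langle\cdot\rangle^\alpha|f|$ and $h_2=\langle\cdot\rangle^\alpha|g|$, we must bound
$$J=\int h_1(v+z)h_2(v+y)\,d\pi,\qquad d\pi=|y+z|^{\gamma-1}\langle y\rangle^{-k}\langle v+z\rangle^{-k}\delta(y\cdot z)\,dy\,dz.$$

On the support of $\pi$, the factor $|y+z|^{\gamma-1}$ is bounded both by $1+|y|^{-1}$ and by $1+|z|^{-1}$. Integrating over the planes, we find that the $z$-marginal and the $y$-marginal of $\pi$ are bounded by constant multiples of
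$$w_1(z)=|z|^{-1}\langle v+z\rangle^{-k},\qquad w_2(y)=|y|^{-1}\langle y\rangle^{-k}.$$
For $1\le q\le2$ we have $\|w_2\|_q\le C$. Splitting at $|z|=|v|/2$ gives $\|w_1\|_q\le C\langle v\rangle^{-1}$. Take $q=(s/2)'\in[1,2]$. By Cauchy–Schwarz and Hölder,
$$J\le\Big(\int h_1^2(v+z)\,d\pi\Big)^{1/2}\Big(\int h_2^2(v+y)\,d\pi\Big)^{1/2}\le C\langle v\rangle^{-1/2}\|h_1\|_s\|h_2\|_s.\qquad∎$$

For a compact time interval $I$ of length $T\le1$, define
$$f^\sharp(z)=\sup_{t\in I}|f(t,Z_tz)|,\qquad\|f\|_{I;p,\beta}=\|f^\sharp\|_{p,\beta},\qquad\mathcal IS(z)=\int_I|S(t,Z_tz)|\,dt.$$
Then $|f(t)|\le U_tf^\sharp$ for $t\in I$. Also put
$$K_hg=G(g,h)+G(h,g)-h\,\ell[g].$$
If $|h|\le Ce^{-|v|^2/8}$, Lemma 6 gives
$$|K_hg|\le C\langle v\rangle^{-\alpha-1/2}[g]_{s,\alpha}.\tag{9}$$

**Proposition 7.** *Let $40\le p<\infty$, $\beta\ge7$ and $|h|\le Ce^{-|v|^2/8}$. Then*
$$\|\mathcal IG(f,g)\|_{p,\beta}\le CT^{1/2}\|f\|_{I;p,\beta}\|g\|_{I;p,\beta},\tag{10}$$
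$$\|\mathcal IK_hg\|_{p,\beta}\le CT^{1/2}\sup_{t\in I}\|g(t)\|_{2p/3,\beta-1/4}.\tag{11}$$
*If $p\ge80$ and $\beta\ge9$, then also*
$$\|\mathcal I(f\,\ell[g])\|_{p/2,\beta-2}\le CT^{1/2}\|f\|_{I;p,\beta}\|g\|_{I;p/2,\beta-2}.\tag{12}$$

*Proof.* Since $U_t$ is a bounded group, we may take $I=[0,T]$.

Let $a_f=[f]_{p/2,\beta-1/4}$. By (5), $\|a_f\|_{L^{4p/3}(\Omega_T)}\le C\|f\|_{I;p,\beta}$. By (7),
$$\langle v\rangle^\beta|G(f,g)|\le C\langle v\rangle^{-1/4}a_fa_g.$$
Applying (6) to $a=a_fa_g\in L^{2p/3}$ proves (10).

For (11), use (9) with $s=2p/3$ and $\alpha=\beta-1/4$, followed by (6).

For (12), let $a=[g]_{p/4,\beta-9/4}$. Estimate (5) with exponent $p/2$ gives $\|a\|_{L^{2p/3}(\Omega_T)}\le C\|g\|_{I;p/2,\beta-2}$. By (7),
$$\langle v\rangle^{\beta-2}\,\mathcal I(f\,\ell[g])\le C\big(\langle v\rangle^\beta f^\sharp\big)\big(\langle v\rangle^{-1}\mathcal Ia\big).$$
Estimate both factors in $L^p$, the second by (6). ∎

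## 4. Proof of Theorem 1(a)

Let $I=[0,T]$. If $\mathcal Tg+qg=S$ with $q\ge0$, then
$$g^\sharp\le|g(0)|+\mathcal IS.\tag{13}$$

**Existence.** Set $f^0(t)=U_tf_0$, and solve along trajectories
$$\mathcal Tf^{k+1}+\ell[f^k]f^{k+1}=G(f^k,f^k),\qquad f^{k+1}(0)=f_0.$$
The iterates are nonnegative. By (10) and (13),
$$\|f^{k+1}\|_{I;p,\beta}\le R+CT^{1/2}\|f^k\|_{I;p,\beta}^2.$$
Thus $\|f^k\|_{I;p,\beta}\le2R$ if $T=T(R)$ is small. In particular, by (7), the coefficients at each step are integrable along almost every trajectory.

The differences $d^k=f^{k+1}-f^k$ satisfy
$$\mathcal Td^k+\ell[f^k]d^k=G(d^{k-1},f^k)+G(f^{k-1},d^{k-1})-f^k\ell[d^{k-1}].$$
Use (10) with exponents $(p/2,\beta-2)$, together with (12):
$$\|d^k\|_{I;p/2,\beta-2}\le CRT^{1/2}\|d^{k-1}\|_{I;p/2,\beta-2}.$$
For small $T$ the iterates converge in this norm. By (8), the limit $f$ solves (2). By Fatou's lemma,
$$\|f\|_{I;p,\beta}\le2R.\tag{14}$$
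Dominated convergence and strong continuity of $U_t$ give $f\in C(I;L^p_\beta)$.

**Uniqueness and stability.** Let $\tilde f$ be a solution just constructed, and let $f$ be any solution bounded in $L^p_\beta$. By (7) with $s=p$, the function $G(f,f)$ is bounded in $L^{p/2}_{\beta-2}$. Hence (13) bounds $\|f\|_{I;p/2,\beta-2}$ in terms of $\sup_t\|f(t)\|_{p,\beta}$.

The difference $g=f-\tilde f$ satisfies
$$\mathcal Tg+\ell[f]g=G(g,f)+G(\tilde f,g)-\tilde f\,\ell[g].\tag{15}$$
Therefore
$$\|g\|_{I;p/2,\beta-2}\le\|g(0)\|_{p/2,\beta-2}+C'T^{1/2}\|g\|_{I;p/2,\beta-2},$$
where $C'$ depends only on the bounds for the two solutions. Absorbing the last term on successive short intervals proves uniqueness and stability. ∎

**Remark 8.** If $f_0\in L^\infty_\beta$ and $\beta\ge10$, estimate the same iterates by (7) with $s=\infty$. This gives $\|f(t)\|_{\infty,\beta}\le C\|f_0\|_{\infty,\beta}$ for a time depending only on an upper bound for $\|f_0\|_{\infty,\beta}$.

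## 5. Linear decay in $L^2$

Let $\nu=\ell[f_*]$, $K=K_{f_*}$ and $\mathcal L=\nu-K$. Then $\mathcal L=e^{-\Phi}L$, where $L$ is the usual linearized collision operator. We use the following classical facts due to Grad; see [4, Ch. 7].

- The collision frequency satisfies $\nu\ge\nu_0>0$.
- The operator $e^\Phi K$ is independent of $x$, compact and self-adjoint on $L^2(\mathbb R^3)$.
- The operator $L$ is nonnegative, with kernel spanned by $(1,v,|v|^2)e^{-|v|^2/4}$.

By bounded perturbation of damped transport, the equation $\mathcal Tg+\mathcal Lg=0$ defines a semigroup $S_t$ on $L^2(D)$. Integration along trajectories gives
$$\|g(t)\|_2^2+2\int_0^t(\mathcal Lg,g)\,ds=\|g(0)\|_2^2.\tag{16}$$
It also shows that $S_t$ preserves $\mathcal H=(f_*\mathcal N)^\perp$.

**Proposition 9.** *There is $\lambda_0>0$ such that $\|S_tg\|_2\le Ce^{-\lambda_0t}\|g\|_2$ for all $g\in\mathcal H$.*

*Proof.* We follow the compactness strategy of [12, 15], using (4) to exclude concentration at the wall. It suffices to prove $\|S_1|_{\mathcal H}\|<1$.

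Otherwise there are $g_k(t)=S_tg_k(0)\in\mathcal H$ with $\|g_k(0)\|_2=1$ and $\|g_k(1)\|_2\to1$. Pass to a subsequence with $g_k(0)\rightharpoonup g(0)$. Put $g(t)=S_tg(0)$ and $h_k=g_k-g$.

**Step 1: compactness.** In the interior,
$$(\partial_t+v\cdot\nabla_x)h_k=\nabla_v\cdot(h_k\nabla\Phi)-\mathcal Lh_k.$$
The averaging lemma of DiPerna and Lions [8] states the following. If $h$ is bounded in $L^2$ and $(\partial_t+v\cdot\nabla_x)h$ is bounded in $L^2_{t,x}H^{-1}_v$, then $\int h\varphi\,dv$ is bounded in $H^{1/4}_{t,x}$ for each $\varphi\in C_c^\infty(\mathbb R^3)$. After localization, it shows that $\int h_k\varphi\,dv\to0$ in $L^2_{\rm loc}(\Omega_1)$.

By (13), $h_k^\sharp$ is bounded in $L^2$. Apply (4) to $h_k^\sharp$ restricted to a sufficiently large bounded set of velocities. It shows that the averages are bounded in $L^{8/3}(\Omega_1)$. They therefore tend to zero in $L^2(\Omega_1)$.

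Approximating $e^\Phi K$ by finite-rank operators gives $Kh_k\to0$ in $L^2((0,1)\times D)$. Hence
$$\|h_k(1)\|_2\le e^{-\nu_0}\|h_k(0)\|_2+o(1).$$
By weak convergence,
$$1-\|g(1)\|_2^2\le e^{-2\nu_0}\big(1-\|g(0)\|_2^2\big)\le e^{-2\nu_0}\big(1-\|g(1)\|_2^2\big).$$
Thus $\|g(1)\|_2=\|g(0)\|_2=1$. By (16), $\mathcal Lg=0$ on $(0,1)$, and so $\mathcal Tg=0$.

**Step 2: rigidity.** We can write $g=(a+r\cdot v+cH)f_*$, with coefficients in $L^2(\Omega_1)$. After mollifying in time and shrinking the interval, we may assume that they are smooth in $t$ and that $g$ is still nonzero. Comparing powers of $v$ in the transport equation gives
$$\nabla c=0,\qquad\nabla r+\nabla r^T=-\dot c\,\mathrm{Id},\qquad\partial_tr+\nabla a=0,\qquad\partial_ta+\Phi\dot c=r\cdot\nabla\Phi.$$
The symmetric gradient of $r$ is constant in $x$, so $r$ is affine in $x$.

Let $\chi(t,x)$ be smooth and compactly supported in time, with no condition at the wall. Since $\chi(t,X_t)$ is continuous across reflections,
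$$\iiint gf_*(\partial_t\chi+v\cdot\nabla\chi)\,dv\,dx\,dt=0.$$
The current $\int vgf_*\,dv$ is a positive constant times $e^{-\Phi}r$. Integration by parts therefore gives $r\cdot n=0$ on $\partial\Omega$.

It follows that $\int_\Omega\operatorname{div}r=0$. Hence $\dot c=0$, and $r(t,\cdot)$ is an infinitesimal rigid motion. The field $\partial_tr=-\nabla a$ is rigid and curl-free, so it is constant in $x$. It is tangent to the boundary of a bounded domain, so it vanishes.

Thus $a=a(t)$ and $\dot a=r\cdot\nabla\Phi=\operatorname{div}(\Phi r)$. Integration over $\Omega$ gives $\dot a=0$, and then $r\cdot\nabla\Phi=0$. We conclude that $g\in f_*\mathcal N$. This contradicts $0\ne g\in\mathcal H$. ∎

## 6. Proof of Theorem 1(b)

Smallness in $L^p$ does not exclude vacuum. As in the large-amplitude theory [10, 9], we need a lower bound for the nonlinear collision frequency. Here it follows from the interior cone condition.

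**Lemma 10.** *There are $\tau,\varepsilon_1,\nu_*>0$ such that every solution with $\sup_{[0,T]}\|f-f_*\|_{p,\beta}\le\varepsilon_1$ satisfies $\ell[f]\ge\nu_*$ almost everywhere on $[\tau,T]\times D$.*

*Proof.* A bounded Lipschitz domain satisfies a uniform interior cone condition. Along backward free orbits,
$$X_{-\sigma}=x-\sigma v+O(\sigma^2),\qquad\partial_vX_{-\sigma}=-\sigma\big(\mathrm{Id}+O(\sigma^2)\big).$$
Hence there are $\tau>0$ and balls $B_x\subset\mathbb R^3$ of fixed radius, for $x\in\Omega$, with the following properties. For $v\in B_x$ and $0<\sigma\le\tau$, the backward free orbit stays in $\Omega$ and has speed at most $2$. Moreover, $v\mapsto X_{-\sigma}(x,v)$ is injective on $B_x$, with Jacobian at least $\sigma^3/2$ in absolute value.

Let $a=[f-f_*]_{p,\beta}$. For $|v|\le2$, Lemma 6 and the identity $G(f_*,f_*)=\nu f_*$ give
$$\ell[f]\le C(1+a),\qquad G(f,f)\ge c-C(a+a^2).$$
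For $t\ge\tau$, put
$$J(v)=\int_0^\tau(a+a^2)(t-\sigma,X_{-\sigma}(x,v))\,d\sigma.$$
By Hölder's inequality and a change of variables,
$$\int_{B_x}J\,dv\le C\int_0^\tau\big(\sigma^{-3/p}\varepsilon_1+\sigma^{-6/p}\varepsilon_1^2\big)d\sigma\le C\varepsilon_1.$$
So $J\le C\varepsilon_1$ on at least half of $B_x$. Since $f$ and $G(f,f)$ are nonnegative, Duhamel's formula gives, on that set,
$$f(t,x,v)\ge e^{-C(\tau+J)}(c\tau-CJ)\ge c'>0,$$
provided $\varepsilon_1$ is small.

The integral of $|v-u|^\gamma$ in $u$ over a set of fixed positive measure is bounded below, uniformly in $v$. The lower bound on $\ell[f]$ follows. ∎

We now prove (b). Let $\varepsilon=\|f_0-f_*\|_{p,\beta}$. Consider the map sending $\psi\in\mathcal N$ to the functional $\varphi\mapsto\int e^\psi f_*^2\varphi$ on $\mathcal N$. Its derivative at zero is a positive definite Gram form. The inverse function theorem gives $f_\infty$, with
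$$|f_\infty-f_*|\le C\varepsilon e^{-|v|^2/8}.$$

Put $g=f-f_\infty$. Then $g(0)\in\mathcal H$ and $\|g(0)\|_{p,\beta}\le C\varepsilon$. With $\Gamma(f,g)=G(f,g)-\ell[f]g$, we can write (15) in two ways:
$$\mathcal Tg+\ell[f]g=K_{f_\infty}g+G(g,g),\tag{17}$$
$$\mathcal Tg+\mathcal Lg=\Gamma(g,f-f_*)+\Gamma(f_\infty-f_*,g).\tag{18}$$

Set
$$\lambda=\tfrac12\min(\lambda_0,\nu_*),\qquad Y=Y(T)=\sup_{t\le T}e^{\lambda t}\|g(t)\|_{p,\beta}.$$
Suppose that $Y$ and $\varepsilon$ are small enough for Lemma 10 to apply on $[0,T]$.

**The $L^2$ estimate.** The right side of (18) equals $\Gamma(f,f)+\mathcal Lg$, so it belongs to $\mathcal H$. Proposition 9, Duhamel's formula and (8) give
$$\sup_{t\le T}e^{\lambda t}\|g(t)\|_2\le C\varepsilon+C(\varepsilon+Y)Y.\tag{19}$$

**The $L^p$ estimate.** For each $\eta>0$,
$$\|g\|_{2p/3,\beta-1/4}\le\eta\|g\|_{p,\beta}+C_\eta\|g\|_2.\tag{20}$$
For large velocities this follows from Hölder's inequality, since $\langle v\rangle^{-1/4}\in L^{2p}(D)$. For bounded velocities it follows by interpolation.

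By (14) and uniqueness, $\|g\|_{I;p,\beta}\le C$ on all sufficiently short intervals $I\subset[0,T]$. Apply (10), (11) and (13) to (17), and absorb the terms containing $|I|^{1/2}$. We obtain a fixed $T_0>0$ such that
$$\|g\|_{I;p,\beta}\le C\|g(\min I)\|_{p,\beta}\qquad\text{whenever }|I|\le T_0.$$

By Lemma 10 and $\ell[f]\ge0$, along almost every trajectory,
$$\exp\Big(-\int_s^t\ell[f]\Big)\le Ce^{-\nu_*(t-s)},\qquad0\le s\le t\le T.\tag{21}$$
Split Duhamel's formula for (17) over the intervals $I_k=[kT_0,(k+1)T_0]\cap[0,t]$. Estimates (10) and (11) yield
$$\|g(t)\|_{p,\beta}\le C\varepsilon e^{-\nu_*t}+C\sum_{kT_0\le t}e^{-\nu_*(t-kT_0)}\Big(\sup_{I_k}\|g\|_{2p/3,\beta-1/4}+\|g(kT_0)\|_{p,\beta}^2\Big).$$
Multiply by $e^{\lambda t}$ and use (19) and (20). After fixing $\eta$ small, we get
$$Y\le C_1\varepsilon+C_1(\varepsilon+Y)Y,$$
with $C_1$ independent of $T$.

The function $Y(T)$ is continuous and $Y(0)\le C\varepsilon$. For small $\varepsilon$ it follows that $Y\le2C_1\varepsilon$ throughout the interval of existence. Part (a) then continues the solution for all time. ∎

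## 7. Pointwise decay

Assume (FT). We need information about the rays from *every* starting point, but no quantitative bound on their number of reflections.

### 7.1. Rays from a fixed point

Let $d$ be the signed distance to $\partial\Omega$, positive in $\Omega$. A contact with the wall is *diffractive* if $d=\dot d=0<\ddot d$. The trajectory passes through such a contact undeflected.

A trajectory is *tame* if it has finitely many contacts in each bounded time interval, each of them transversal or diffractive. A trajectory starting on the wall with outward velocity is reflected at time zero.

**Lemma 11.** *Fix any $x\in\overline\Omega$.*

1. *For almost every $v$, the trajectory $X_t(x,v)$ is defined and tame for all $t\ge0$.*
2. *Along a tame trajectory with only transversal contacts, $\det\partial_vX_t\neq0$ except at countably many times. Moreover, for every null set $N\subset\overline\Omega$, the set $\{(t,v):X_t(x,v)\in N\}$ is null.*
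3. *If $x_j\to x$ in $\overline\Omega$, then $X_t(x_j,v)\to X_t(x,v)$ for almost every $v$ and all $t\ge0$.*

*Proof.* By Sard's theorem, we may discard all $v$ for which $H(x,v)$ is a critical value of $\Phi$. The Hamiltonian vector field then has no zero on the energy surface. We also discard $v=0$. If $x\in\partial\Omega$, it suffices for (1) and (2) to treat strictly inward $v$.

**Step 1: contacts do not accumulate.** This is a version of a result of Melrose and Sjöstrand [19]; see also [14, §24.3]. We include a proof.

In normal coordinates, $H=\xi^2/2+h(d,y)$, where $\xi=\dot d$ and $y\in T^*\partial\Omega$. Reflection changes only the sign of $\xi$. Let $\mathcal Y$ be the Hamiltonian vector field of $h_0=h(0,\cdot)$, and put $q=-\partial_dh(0,\cdot)$. Between contacts,
$$\ddot d=q(y)+O(|d|),\qquad\dot y=\mathcal Y(y)+O(|d|).$$

Consider a trajectory, with or without reflections, that tends to a tangential state $(d,\xi,y)=(0,0,y_*)$ as $t\uparrow t_*$. Put $s=t_*-t$, and let primes denote derivatives in $s$. Define
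$$\alpha(s)=q(e^{-s\mathcal Y}y_*),\qquad\bar d(s)=\sup_{[0,s]}|d|.$$
Gronwall's inequality gives $|y-e^{-s\mathcal Y}y_*|\le Cs\bar d$. Hence, between contacts,
$$d''=\alpha+O(\bar d).\tag{22}$$
Reflections preserve $|d'|$, so $|d'(s)|\le\int_0^s(|\alpha|+C\bar d)$. Thus $\alpha=O(s^k)$ implies
$$\bar d=O(s^{k+2}),\qquad d'=O(s^{k+1}).\tag{23}$$

Apply this first to the free orbit through the tangential state. By (FT), $\alpha$ cannot vanish to infinite order. Therefore
$$\alpha(s)=cs^k(1+O(s))\quad\text{for some }k\ge0\text{ and }c\ne0.\tag{24}$$

Now suppose that a trajectory is tame before $t_*$ and that its contacts accumulate at $t_*$. The variable $y$ has a limit. The function $|\xi|$ is Lipschitz and vanishes between any two contacts. So the trajectory tends to a tangential state, and (22)–(24) apply.

If $c>0$, then $d''>0$ between contacts for small $s$. This is impossible, because $d$ is positive between consecutive zeros.

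If $c<0$, put
$$w=d+\frac{(d')^2}{2|\alpha|}.$$
This function is nonnegative and continuous across reflections. It tends to zero as $s\downarrow0$ by (23). By (22),
$$w'=\frac{d'}{|\alpha|}\,O(\bar d)-\frac{|\alpha|'}{|\alpha|}\,\frac{(d')^2}{2|\alpha|}\le C\sup_{(0,s]}w.$$
Here we used $|d'|/|\alpha|=O(s)$ and $|\alpha|'/|\alpha|=k/s+O(1)\ge-C$. Thus $w$, and hence $d$, vanishes for small $s$. This is again a contradiction.

**Step 2: smooth branches.** Follow the free flow from $(x,v)$, reflect at $j$ chosen transversal crossings of $\partial\Omega$, and ignore all other intersections. By the implicit function theorem, the admissible tuples $(v,t_1,\dots,t_j)$ form a manifold that is locally a graph over $v$.

We obtain countably many smooth maps $(t,v)\mapsto z(t,v)$ on open sets, which we call *branches*. Every free arc reached after finitely many transversal or diffractive contacts, including its endpoint, is covered by branches.

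Transversal reflections preserve the symplectic form. Hence, for fixed $t$, a branch is the restriction to $\{x\}\times\mathbb R^3$ of a local symplectic diffeomorphism that preserves $H$ and its Hamiltonian vector field.

**Step 3: degenerate contacts are negligible.** By Step 1, a trajectory can cease to be tame only by reaching, along a branch, a state with $d=\xi=q(y)=0$. Indeed, a tangential state with $q<0$ cannot be reached along a free arc in $\Omega$.

Let $e$ be the energy. By (24), such a state lies in one of the sets
$$\Sigma_{k,e}=\{d=\xi=0,\ h_0=e,\ \mathcal Y^kq=0,\ \mathcal Y^{k+1}q\ne0\},\qquad k\ge0.$$
The Poisson bracket of $h_0$ and $\mathcal Y^kq$ is nonzero there. So $\Sigma_{k,e}$ is a two-dimensional *symplectic* submanifold.

Suppose $z(t_0,v_0)\in\Sigma_{k,e}$. Near this point, project the energy surface along the free flow onto its four-dimensional symplectic space of orbits. The image of $\Sigma_{k,e}$ is locally a symplectic surface.

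On the other hand, the sphere $\{x\}\times\{v:H(x,v)=e\}$ is isotropic. The Hamiltonian field is not tangent to it, since $v\ne0$. So the branch, followed by the projection, immerses this sphere as a *Lagrangian* surface.

A symplectic surface and a Lagrangian surface cannot have the same tangent plane. Their intersection is therefore locally contained in a curve. Thus the $v$ near $v_0$ on the sphere that reach $\Sigma_{k,e}$ at a time near $t_0$ have zero area.

Take the countable union over neighborhoods, branches and $k$, and then integrate in $e$. This proves (1).

**Step 4: conjugate times are isolated.** This is the fact underlying Asano's lemma, as used in [15]. On a branch, let $J(t)=\partial_vX$, so that $\dot J=\partial_vV$. Since the branch is a Lagrangian immersion,
$$J^T\dot J=\dot J^TJ,\qquad\ker J\cap\ker\dot J=\{0\}.$$
Hence $\dot J(t_0)$ maps $\ker J(t_0)$ isomorphically onto $(\operatorname{ran}J(t_0))^\perp$. If this kernel has dimension $l$, then
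$$\det J(t)=c(t-t_0)^l(1+o(1)),\qquad c\ne0.$$
The zeros of $\det J$ are therefore isolated in time. So the position map of each branch is a submersion at almost every $(t,v)$, and it pulls null sets back to null sets. There are countably many branches, which proves (2).

**Step 5: continuity.** Take $v$ such that the trajectories from $x$ and from every $x_j$ are tame. Convergence persists through each transversal reflection, by the implicit function theorem.

Near a diffractive contact of the limiting trajectory, $\ddot d>0$. A nearby trajectory has at most one contact there, because after that contact $\dot d\ge0$ and $\ddot d>0$. Its normal velocity at the contact tends to zero as $j\to\infty$. Hence convergence persists through diffractive contacts as well. This proves (3). ∎

### 7.2. Non-concentration after two flights

Fix $\kappa>0$ and let $d\varpi=e^{-\kappa\sigma}\langle v\rangle^{-4}d\sigma\,dv$. This is a finite measure on $(0,\infty)\times\mathbb R^3$. For bounded Borel $u\ge0$ on $\mathbb R\times\overline\Omega$, define
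$$Pu(t,x)=\int u(t-\sigma,X_\sigma(x,v))\,d\varpi.$$

**Lemma 12.** *For every $\eta>0$,*
$$\sup P^2u\le\eta\sup u+C_\eta\sup_t\|u(t)\|_{L^1(\Omega)}.$$

*Proof.* Let $\mathcal O$ be the set of $(x,\sigma,v)\in\Omega\times(0,\infty)\times\mathbb R^3$ such that:

- the trajectory has finitely many contacts up to time $\sigma$, all transversal;
- $X_\sigma\in\Omega$ and $\det\partial_vX_\sigma\ne0$.

This set is open, and $X$ is smooth on it. It has full measure by Section 2.1 and Lemma 11(2). Consequently,
$$\zeta(x)=\varpi\{(\sigma,v):(x,\sigma,v)\notin\mathcal O\}$$
is upper semicontinuous on $\Omega$ and vanishes almost everywhere. So the set $\mathcal B=\partial\Omega\cup\{\zeta\ge\eta\}$ is compact and null.

Put $\chi_j=\min\{1,(2-j\operatorname{dist}(\cdot,\mathcal B))_+\}$. By Lemma 11(3), $P\chi_j$ is continuous on $\overline\Omega$. By Lemma 11(2), it decreases to zero at every point. Dini's theorem gives $j$ with $P\chi_j\le\eta$ on $\overline\Omega$.

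The function $1-\chi_j$ is supported in a compact set $\mathcal K\subset\{\zeta<\eta\}$. For $x_0\in\mathcal K$, choose a compact set $E$ of pairs $(\sigma,v)$ such that
$$\{x_0\}\times E\subset\mathcal O,\qquad\varpi(E^c)<\eta.$$
Cover $E$ by finitely many product neighborhoods on which $v\mapsto X_\sigma(x,v)$ is injective with Jacobian bounded away from zero, uniformly for $x$ near $x_0$. Changing variables gives, for such $x$,
$$Pu(t,x)\le\eta\sup u+C\sup_t\|u(t)\|_{L^1}.$$
By compactness, this holds on all of $\mathcal K$ with one constant $C_\eta$.

Finally,
$$P^2u=P(\chi_jPu)+P((1-\chi_j)Pu)\le C\eta\sup u+C_\eta\sup_t\|u(t)\|_{L^1},$$
where $C$ depends only on the mass of $\varpi$. Rescaling $\eta$ completes the proof. ∎

Since the flow preserves measure, $P$ respects equality almost everywhere. The lemma therefore also holds with essential suprema.

### 7.3. Proof of Theorem 2

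Put $\delta=\|f_0-f_*\|_{80,\beta-1/20}$. Since $\langle v\rangle^{-4}$ is integrable,
$$\delta\le C\|f_0-f_*\|_{\infty,\beta}.$$
Splitting into large and bounded velocities shows that $\delta$ is arbitrarily small when $\varepsilon_A$ is small.

Theorem 1, with exponents $(80,\beta-1/20)$, gives a global solution satisfying (21). For $g=f-f_\infty$, Hölder's inequality gives
$$\|g(t)\|_{16,\beta-1/4}\le C\|g(t)\|_{80,\beta-1/20}\le C\delta e^{-\lambda t}.\tag{25}$$

Take $\kappa=\nu_*/2$ and $\theta\in\{0,\lambda\}$. Suppose that $g$ is bounded in $L^\infty_\beta$ on $[0,T]$. On this interval define
$$a=e^{\theta t}[g]_{16,\beta-1/4},\qquad u=a^{16}=\int\langle v\rangle^{-4}\big(e^{\theta t}\langle v\rangle^\beta|g|\big)^{16}dv.$$
Extend both functions by zero to other times, and let $\bar u=\|u\|_\infty$. By (25), $\sup_t\|u(t)\|_{L^1}\le C\delta^{16}$.

Apply Duhamel's formula to (17). Using (7), (9), (21) and the reversibility relation $X_{-\sigma}(x,v)=X_\sigma(x,-v)$, we obtain
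$$
\begin{aligned}
e^{\theta t}\langle v\rangle^\beta|g(t,x,v)|\le{}&C\|g(0)\|_{\infty,\beta}\\
&+C\int_0^te^{-\kappa\sigma}\big(a\,(1+[g]_{16,\beta-1/4})\big)(t-\sigma,X_\sigma(x,-v))\,d\sigma.
\end{aligned}\tag{26}
$$

**Boundedness.** Take $\theta=0$. Raise (26) to the power $16$ and integrate against $\langle v\rangle^{-4}dv$. Jensen's inequality gives
$$u\le C_A+CP(u+u^2).$$
Squaring gives $u^2\le C_A+CP(u^2+u^4)$. Substituting both bounds into the first yields $u\le C_A+CP^2(u+u^4)$. By Lemma 12,
$$\bar u\le C_A'+C(1+\bar u^3)(\eta\bar u+C_\eta\delta^{16}),\tag{27}$$
where $C_A'$ is independent of $T$ and $\eta$.

By (26), there is $A_1=A_1(A)\ge\|g(0)\|_{\infty,\beta}$ such that $\bar u\le C_A'+1$ implies $\|g\|_{\infty,\beta}\le A_1$ on $[0,T]$.

By Remark 8 and uniqueness, there are $T_1>0$ and $A_2\ge A_1$, depending only on $A_1$, such that
$$\|g(t_0)\|_{\infty,\beta}\le A_1\quad\Longrightarrow\quad\sup_{[t_0,t_0+T_1]}\|g\|_{\infty,\beta}\le A_2.$$

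If $\|g\|_{\infty,\beta}\le A_2$ on $[0,T]$, then $\bar u\le CA_2^{16}$. Choose $\eta$, and then $\varepsilon_A$, so that the last term in (27) is at most $1$. The bound $A_2$ then improves to $A_1$. Induction in steps of length $T_1$ gives $\|g(t)\|_{\infty,\beta}\le A_1$ for all $t\ge0$.

**Decay.** Take $\theta=\lambda$. The factor $1+[g]_{16,\beta-1/4}$ in (26) is now at most $C_A$. Hence
$$u\le C_A\|g(0)\|_{\infty,\beta}^{16}+C_APu.$$
Iterate once and apply Lemma 12 with $\eta$ small enough to absorb $\bar u$. Uniformly in $T$,
$$\bar u\le C_A\big(\|g(0)\|_{\infty,\beta}^{16}+\delta^{16}\big)\le C_A\|f_0-f_*\|_{\infty,\beta}^{16}.$$
Inserting this in (26) proves Theorem 2. ∎
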